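\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}

\title[Borel Anosov representations into orthogonal and exceptional groups]{Borel Anosov representations into split orthogonal and exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
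We prove that every closed surface group of genus at least $2$ has Borel Anosov representations that are not Hitchin into $\SO_0(n+1,n)$ for $n\geq 3$, into $\SO_0(n,n)$ for $n\geq 4$, and into each of the five split exceptional groups. They come from a criterion that opens, at second order, the missing eigenvalue gaps of a representation factoring through $\SL(2,\R)$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction.}

Let $\Gamma_g$ be the fundamental group of a closed oriented surface of genus $g\geq 2$, and let $G$ be a split real simple Lie group. A \emph{Hitchin} representation $\Gamma_g\to G$ is a deformation of a Fuchsian representation into a principal three-dimensional subgroup of $G$ \cite{Hit}. Hitchin representations are \emph{Borel Anosov}, which is the strongest of the Anosov properties \cite{Lab,FG,GW}. It is natural to ask for which groups $G$ this property characterizes them.

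\medskip

The question has mostly been studied for special linear groups, see \cite{Can,CT}. Barbot \cite{Bar} observed that the sum of a Fuchsian representation and a trivial one is Borel Anosov in $\SL(3,\R)$, and similar sums work in every odd dimension. Examples in even dimension were found only recently, in $\SL(6k,\R)$, by Yao and Zhang \cite{YZ}. In the opposite direction, Davalo \cite{Dav} proved that a Borel Anosov representation into $\Sp(4,\R)$, which is locally isomorphic to $\SO_0(3,2)$, is Hitchin as soon as it is maximal.

For orthogonal and exceptional groups Barbot's construction has no analogue. In these types the weighted Dynkin diagram of every non-principal $\fsl_2$-triple has a zero \cite{CM}, so a Borel Anosov representation that factors through $\SL(2,\R)$ is Hitchin. Anosov deformations of non-principal triples have been constructed in many simple groups by Bronstein, Davalo and Li \cite{BDL}. To our knowledge, however, no Borel Anosov representation outside the Hitchin components was known in the groups below. We show that each of them has one.

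\begin{thm}\label{thm:main}
Let $G$ be the connected adjoint split real group of type $B_n$ with $n\geq3$, $D_n$ with $n\geq 4$, $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$. For every $g\geq2$ there is a Borel Anosov representation $\Gamma_g\to G$ that is not Hitchin.
\end{thm}

These representations lift to every connected linear group with the same Lie algebra, because they are deformations of representations that factor through $\SL(2,\R)$. The only simple split orthogonal algebras left out are $\fso(2,1)$, where the statement is false, and $\fso(3,2)$ and $\fso(3,3)$, which we do not decide. Types $A$ and $C$ are not considered here. Theorem \ref{thm:main} follows from a more precise statement.

\begin{thm}\label{thm:precise}
Consider one of the following inclusions of split real Lie algebras, where $n\geq4$:
$$B_{n-2}+B_1\subset B_n,\quad A_1+A_1\subset G_2,\quad B_4\subset F_4,\quad A_1+D_6\subset E_7,\quad D_8\subset E_8.$$
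There is a principal $\fsl(2,\R)$ in such a subalgebra with the following property. Its composition $\rho_0$ with any Fuchsian representation of $\Gamma_g$ is not Borel Anosov, but is the origin of a continuous path $(\rho_\varepsilon)$ whose other points are all Borel Anosov.
\end{thm}

One step of the proof uses an elementary lemma from \cite{Dav}. Davalo projects a boundary curve to the space of quadratic forms on a plane. He then uses the fact that a curve whose derivative lies in a convex cone cannot leave that cone, and concludes that certain eigenvalue gaps cannot exist. We use the same space and the same fact to force a gap to exist. Each root that vanishes on $\rho_0$ gives an $\SL(2,\R)$-valued cocycle over the geodesic flow, hence a curve of quadratic forms on a plane. We choose the deformation so that its first order term preserves an indefinite form, and therefore does not move this curve. The derivative of the curve is then governed by the second order term, and we show that it points into the cone of scalar products.

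\medskip

Section \ref{sec:cone} contains the cone argument. In this use it is a case of the method of monotone quadratic forms and invariant cones of Lewowicz and Wojtkowski \cite{Lew,Woj}. In Section \ref{sec:def} we deform $\rho_0$ along a holomorphic differential. In Section \ref{sec:second} we express the second order term through functions $\Phi_j$ that do not depend on $G$, and deduce our criterion, Theorem \ref{thm:criterion}. Sections \ref{sec:orth} and \ref{sec:exc} check it for the orthogonal and the exceptional groups.

For quadratic differentials the positivity of $\Phi_1$ amounts to Wolpert's convexity of length functions \cite{Wolp}, in the form given by Wolf \cite{Wolf}, and inequality \eqref{eq:wolf} is adapted from Wolf's paper. First variations of eigenvalues along holomorphic differentials were computed by Labourie and Wentworth \cite{LW}. The idea of obtaining Borel Anosov representations from the sign of a second variation is due to Yao and Zhang \cite{YZ}, who apply it near the Barbot representation.

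\section{Anosov representations.}\label{sec:anosov}

Let $\g$ be a split real simple Lie algebra and $G$ its connected adjoint group. Fix a split Cartan subalgebra $\fa$ and a set of simple roots $\Pi$. Let $\lambda:G\to\fa$ be the Jordan projection, with values in the closed positive Weyl chamber. We view $\Gamma_g$ as a cocompact lattice of $\PSL(2,\R)$, chosen arbitrarily. We write $S$ for the quotient hyperbolic surface and $|\gamma|$ for the translation length of $\gamma\in\Gamma_g$.

The following characterization can serve as a definition.

\begin{thm}[{Kassel--Potrie \cite[Section 4]{KP}}]\label{thm:KP}
A representation $\rho:\Gamma_g\to G$ is Borel Anosov if and only if there is $c>0$ such that $\alpha(\lambda(\rho(\gamma)))\geq c|\gamma|$ for all $\alpha\in\Pi$ and $\gamma\in\Gamma_g$.
\end{thm}

Hitchin representations form a union of connected components of the space of representations, and they are all Borel Anosov \cite{Lab,FG,GW}.

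\begin{defn}
A continuous path of representations $(\rho_\varepsilon)_{0\leq\varepsilon\leq\varepsilon_0}$, with $\varepsilon_0>0$, is \emph{opening} if $\rho_\varepsilon$ is Borel Anosov exactly when $\varepsilon>0$.
\end{defn}

\begin{lem}\label{lem:fold}
No representation on an opening path is Hitchin. An opening path remains opening after composition with one of the standard inclusions $G_2\subset B_3$, $B_{n-1}\subset D_n$ and $F_4\subset E_6$.
\end{lem}

\begin{proof}
If one point of the path were Hitchin, then $\rho_0$ would be Hitchin, hence Borel Anosov.

For each of the three inclusions, restriction maps the simple roots of the larger algebra onto the simple roots of the smaller one. So the inclusion induces a homomorphism of adjoint groups that preserves $\min_{\alpha\in\Pi}\alpha\circ\lambda$. Theorem \ref{thm:KP} concludes.
\end{proof}

\section{Curves of quadratic forms on a plane.}\label{sec:cone}

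\begin{lem}[{\cite[Lemma 5.1]{Dav}}]\label{lem:cone}
Let $\mathcal C$ be a closed convex cone in a finite dimensional vector space. If $\eta$ is a $\mathcal C^1$ curve with $\eta(0)\in\mathcal C$ and $\eta'(t)\in\mathcal C$ for all $t\geq0$, then $\eta(t)\in\mathcal C$ for all $t\geq0$.
\end{lem}

We apply this to the cone of non-negative quadratic forms on $\R^2$. Set
$$X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad Y=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
The point of the next statement is that the function $f$ is arbitrary.

\begin{prop}\label{prop:cone}
Let $c>0$, and let $u_t\in\SL(2,\R)$ be a $\mathcal C^1$ path with $u_0=1$ and
$$u_t^{-1}\dot u_t=f(t)X+\mu(t)Y+E(t),\qquad \mu(t)\geq 2c,\quad \|E(t)\|\leq c.$$
For every $T>0$, the matrix $u_T$ has real eigenvalues and spectral radius at least $e^{cT}$.
\end{prop}

\begin{proof}
Let $q(v)=vYv^{\top}$ on row vectors, and write $v_t=vu_t$. Since $XY$ is skew-symmetric,
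$$\frac{d}{dt}q(v_t)=2\mu|v_t|^2+2v_tEYv_t^\top\geq 2c|v_t|^2\geq 2c\,q(v_t).$$
So the curve of quadratic forms $\eta(t):v\mapsto e^{-2ct}q(vu_t)-q(v)$ starts at $0$ and has its derivative in the cone of non-negative forms. By Lemma \ref{lem:cone}, $q(vu_T)\geq e^{2cT}q(v)$ for all $v$. Iterating from $v=(1,0)$ gives $|vu_T^N|\geq e^{cNT}$ for all $N\geq 1$. This bounds the spectral radius, and the eigenvalues are real because $\det u_T=1$.
\end{proof}

\section{Deformations of a Fuchsian representation.}\label{sec:def}

We use the basis $h=\frac12Y$, $h'=\frac12X$, $k=\frac12YX^{-1}\cdot(-1)$ of $\fsl(2,\R)$. It satisfies
$$[k,h]=h',\qquad[k,h']=-h,\qquad[h,h']=-k.$$
Let $V_j$ be the irreducible representation of dimension $2j+1$. We call $j$ its \emph{spin}. The eigenvalues of $h$, called \emph{weights}, are $-j,-j+1,\dots,j$, and $h^2+h'^2-k^2$ acts by $j(j+1)$. When $j$ is an integer, $r=\exp(\pi k)$ acts as an involution that exchanges opposite weights, and it acts by $(-1)^j$ on the line of weight zero.

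\medskip

For an integer $0\leq j\leq 2l$, let $t^l_j$ be the orthogonal polynomial of degree $j$ for the counting measure on $\{-l,\dots,l\}$, normalized by $t_j^l(l)=1$. The module $\End(V_l)$ is the sum of one copy of each spin $0,1,\dots,2l$. These summands are orthogonal for the trace form, and polynomials of degree at most $j$ in $h$ lie in the first $j+1$ of them. So \emph{the weight zero line of the summand of spin $j$ is spanned by $t_j^l(h)$}. One has $t^l_1(m)=m/l$, and $t^l_3$ is proportional to
$$p_l(m)=5m^3-\bigl(3l(l+1)-1\bigr)m.$$
We write $P_j$ for the Legendre polynomials.

\begin{lem}\label{lem:sign}
If $l$ is an integer and $j<2l$ is odd, then $t_j^l(1)P_j'(0)>0$.
\end{lem}

\begin{proof}
Both $t=t_j^l$ and $P_j$ are odd, with $j$ simple real zeros and positive leading coefficient. Hence they have the same sign just to the right of $0$. It remains to see that $t$ has no zero $y\in(0,1]$. If it had one, the polynomial $t(m)^2/(m(m-y))$ would be non-negative on $\{-l,\dots,l\}$ and not identically zero there. But its sum over this set vanishes by orthogonality.
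\end{proof}

Let $\kappa$ be a positive multiple of the Killing form of $\g$.

\begin{defn}\label{def:adm}
An \emph{admissible triple} $(\theta,\fs,V)$ consists of:
\begin{itemize}
\item[(i)] a Cartan involution $\theta$ of $\g$;
\item[(ii)] a copy $\fs\subset\g$ of $\fsl(2,\R)$ on which $\theta$ agrees with $r$, and such that all spins of the $\fs$-module $\g$ are integers at least $1$;
\item[(iii)] an irreducible $\fs$-submodule $V\subset\g$, of spin $J$, on which $\theta=(-1)^{J+1}r$.
\end{itemize}
\end{defn}

Fix such a triple until the end of Section \ref{sec:second}. The inclusion of $\fs$ integrates to a homomorphism $\PSL(2,\R)\to G$, whose restriction to $\Gamma_g$ is denoted by $\rho_0$. Let $\g_0=\ker(\ad h)$, and let $\pi_0:\g\to\g_0$ be the projection along the other weight spaces.

We equip $\g$ with the scalar product $\langle u,v\rangle=-\kappa(u,\theta v)$. Choose an orthonormal basis $(x_m)_{|m|\leq J}$ of $V$ such that $x_m$ has weight $m$ and $x_{-m}=-\theta x_m$. For $m=0$ this is condition (iii). For $1\leq m\leq J$, set $Z_m=[x_m,x_{-m}]\in\g_0$. Then
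\begin{equation}\label{eq:mean}
\kappa(A,Z_m)=\langle[A,x_m],x_m\rangle\quad\text{for all }A\in\g_0.
\end{equation}

Let $Z^j$ be the component of $Z_J$ in the isotypic summand of $\g$ of spin $j$. From now on sums over $j$ run through the odd integers $j<2J$, and $t_j=t_j^J$.

\begin{lem}\label{lem:WE}
One has $Z_m=\sum_jt_j(m)Z^j$. Moreover $Z^j=0$ if and only if the bracket $\Lambda^2V\to\g$ vanishes on the summand of spin $j$.
\end{lem}

\begin{proof}
The form $\kappa$ identifies $\Lambda^2V$ with $\fso(V)$, which is the sum of the summands of odd spin of $\End(V)$. The bivector $x_m\wedge x_{-m}$ becomes the diagonal matrix with entries $\pm1$ at the weights $\pm m$ and $0$ elsewhere. This matrix equals $\sum_j2t_j(m)\|t_j\|^{-2}\,t_j(h)$. Both claims follow because the bracket is equivariant and $t_j(J)=1$.
\end{proof}

Let $x\in V\otimes\C$ be a unit vector with $[k,x]=-iJx$. Then $[h+ih',x]=0$. Also $\theta x=-x$, so $\kappa(x,\bar x)=1$. The element $z=-2i[x,\bar x]$ is real and commutes with $k$. Let $z_j$ be its isotypic components.

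\begin{lem}\label{lem:cayley}
One has $z=\sum_jz_j$, $\pi_0(z_j)=0$ and $\pi_0([h',z_j])=2P_j'(0)Z^j$.
\end{lem}

\begin{proof}
Choose $w\in\PSL(2,\C)$ with $w\cdot h=ik$. The vectors $wx_J$ and $wx_{-J}$ are multiples of $x$ and $\bar x$. The two factors have product $1$, since $w$ preserves $\kappa$. Hence $z_j=-2i\,wZ^j$.

The zonal spherical function of $V_j$ is $P_j$. This means that for $u\in\PSL(2,\C)$ one has $\pi_0(uZ^j)=P_j(s)Z^j$, where $s$ is the $h$-coordinate of $u\cdot h$ in the basis $(h,h',k)$. Since $e^{\tau\ad h'}(ik)=i\cosh(\tau)k+i\sinh(\tau)h$, we get
$$\pi_0(e^{\tau\ad h'}z_j)=-2iP_j(i\sinh\tau)Z^j.$$
Take the value and the derivative at $\tau=0$.
\end{proof}

We identify the unit tangent bundle $T^1S$ with $\Gamma_g\backslash\PSL(2,\R)$. Let $H,H',K$ be the vector fields defined by $h,h',k$. The geodesic flow is $p\mapsto p_t=p\exp(th)$. The operator $\Delta=H^2+H'^2$ acts as the Laplacian on functions on $S$.

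Let $(\mathcal E,\nabla)$ be the flat bundle over $S$ with fiber $\g$ defined by $\rho_0$. Evaluating on $H$ and $H'$, we describe a $1$-form $A$ with values in $\mathcal E$ by two maps $a,a':T^1S\to\g$ such that
\begin{equation}\label{eq:equiv}
(K+\ad k)a=a',\qquad(K+\ad k)a'=-a.
\end{equation}
The connection $\nabla+A$ is flat if and only if
$$DA+[a,a']=0,\qquad\text{where}\quad DA=(H+\ad h)a'-(H'+\ad h')a$$
is the twisted exterior derivative. Suppose this holds, and let $p$ be a point of the closed orbit of $\gamma\in\Gamma_g$. The holonomy of $\gamma$ is then conjugate to $u_{|\gamma|}$, where
\begin{equation}\label{eq:hol}
u_0=1,\qquad u_t^{-1}\dot u_t=h+a(p_t).
\end{equation}

By Riemann--Roch, $S$ carries a non-zero holomorphic differential of degree $J+1$. It is given by a function $b:T^1S\to\C$ with
$$Kb=i(J+1)b,\qquad(H+iH')b=0.$$
Set $\beta=|b|^2$ and $R_j=(j(j+1)-\Delta)^{-1}\beta$. By the maximum principle these functions on $S$ satisfy $R_j>0$ and $R_j\leq R_1$.

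From $(H-iH')(H+iH')=\Delta-iK$ we get $\Delta b=-(J+1)b$. Hence $\Delta\beta\geq-2(J+1)\beta$, and the maximum principle gives
\begin{equation}\label{eq:wolf}
\beta\leq\bigl(j(j+1)+2J+2\bigr)R_j.
\end{equation}

\begin{prop}\label{prop:flat}
There is an analytic family of flat connections $\nabla+A_\varepsilon$, for $\varepsilon$ small, such that $A_\varepsilon(H)=\varepsilon a_1+\varepsilon^2a_2+O(\varepsilon^3)$ uniformly on $T^1S$, with
$$a_1=bx+\bar b\bar x,\qquad\pi_0(a_2)=\sum_j2P_j'(0)R_jZ^j.$$
\end{prop}

\begin{proof}
Let $a_1'=i(bx-\bar b\bar x)$. Since $(K+\ad k)(bx)=ibx$, the pair $A_1=(a_1,a_1')$ satisfies \eqref{eq:equiv}. Since $H+iH'$ kills $b$ and $\ad(h+ih')$ kills $x$, we have $DA_1=0$. Moreover $[a_1,a_1']=\beta z$.

Let $\psi=\sum_jR_jz_j$, so that $(K+\ad k)\psi=0$, and set
$$a_2=-(H'-\ad h')\psi,\qquad a_2'=(H-\ad h)\psi.$$
The pair $A_2=(a_2,a_2')$ satisfies \eqref{eq:equiv}, and
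$$DA_2=\bigl(\Delta-(\ad h)^2-(\ad h')^2\bigr)\psi=\sum_j\bigl(\Delta R_j-j(j+1)R_j\bigr)z_j=-\beta z.$$
So $\nabla+\varepsilon A_1+\varepsilon^2A_2$ is flat up to order $2$. Lemma \ref{lem:cayley} gives the formula for $\pi_0(a_2)$.

We finish by the usual Kuranishi argument. The spin $0$ does not occur in $\g$, and $\Gamma_g$ is Zariski dense in $\PSL(2,\R)$. Hence $H^2(S,\mathcal E)=0$ by Poincar\'e duality. By Hodge theory, $D$ has a bounded right inverse $\mathcal P$ from $\mathcal C^{0,1/2}$ two-forms to $\mathcal C^{1,1/2}$ one-forms. Write $Q(A)=[a,a']$. By the implicit function theorem, the equation
$$B=-\mathcal P\bigl(Q(\varepsilon A_1+\varepsilon^2A_2+B)-\varepsilon^2Q(A_1)\bigr)$$
has an analytic solution $B_\varepsilon=O(\varepsilon^3)$. Then $A_\varepsilon=\varepsilon A_1+\varepsilon^2A_2+B_\varepsilon$ defines a flat connection.
\end{proof}

We denote by $\rho_\varepsilon:\Gamma_g\to G$ the holonomy of $\nabla+A_\varepsilon$. It depends continuously on $\varepsilon$.

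\section{From the second variation to the Anosov property.}\label{sec:second}

\begin{nota}
A \emph{coboundary} is a function $H\chi$, where $\chi$ is continuous on $T^1S$ and $\mathcal C^1$ along the flow. For continuous functions, we write $f\succeq f'$ if $f-f'$ is bounded below by a coboundary. We write $f\succ0$ if $f\succeq c$ for some constant $c>0$.
\end{nota}

Write $a_1=\sum_m\xi_mx_m$. Since $\theta a_1=-a_1$, we have $\xi_{-m}=\xi_m$. For $m\neq0$, the equation
\begin{equation}\label{eq:y}
Hy_m+my_m=\xi_m
\end{equation}
has a unique continuous solution. It is $y_m(p)=\int_0^\infty e^{-ms}\xi_m(p_{-s})\,ds$ for $m>0$, and $y_m(p)=-\int_0^\infty e^{ms}\xi_m(p_{s})\,ds$ for $m<0$. We define
$$C_m=\frac m2\bigl(y_m^2+y_{-m}^2\bigr)\geq0,\qquad\Phi_j=2P_j'(0)R_j+\sum_{m=1}^Jt_j(m)C_m.$$
These functions involve only $b$ and the abstract module $V_J$ with its vectors $x$ and $x_m$. They do not involve the bracket of $\g$.

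\begin{lem}\label{lem:normal}
For small $\varepsilon$, a gauge transformation that is continuous on $T^1S$ and $\mathcal C^1$ along the flow turns $h+A_\varepsilon(H)$ into a map $\ell_\varepsilon:T^1S\to\g_0$ of the form
$$\ell_\varepsilon=h+\varepsilon\xi_0x_0+\varepsilon^2\sum_j\widetilde\Phi_jZ^j+O(\varepsilon^3),$$
where each $\widetilde\Phi_j-\Phi_j$ is a coboundary.
\end{lem}

\begin{proof}
Let $\g_\perp=\ker\pi_0$. For $N:T^1S\to\g_\perp$, multiplying the solutions of \eqref{eq:hol} on the right by $\exp N(p_t)$ replaces $h+A_\varepsilon(H)$ by
$$\ell(\varepsilon,N)=e^{-\ad N}\bigl(h+A_\varepsilon(H)\bigr)+\frac{1-e^{-\ad N}}{\ad N}(HN).$$
The derivative of $(1-\pi_0)\ell$ with respect to $N$ at $(0,0)$ is $N\mapsto HN+[h,N]$. By the formulas that solve \eqref{eq:y}, this is an isomorphism from the Banach space of continuous $\g_\perp$-valued maps that are $\mathcal C^1$ along the flow onto the space of continuous $\g_\perp$-valued maps. The implicit function theorem gives an analytic family $N_\varepsilon=\varepsilon N_1+\varepsilon^2N_2+\cdots$ such that $\ell_\varepsilon=\ell(\varepsilon,N_\varepsilon)$ takes values in $\g_0$.

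At order one we find $HN_1+[h,N_1]=-(a_1-\xi_0x_0)$, so $N_1=-\sum_{m\neq0}y_mx_m$. The term of order two is
$$\pi_0\Bigl(a_2-[N_1,a_1]-\tfrac12\bigl[N_1,HN_1+[h,N_1]\bigr]\Bigr)=\pi_0(a_2)-\tfrac12\pi_0[N_1,a_1],$$
which equals
$$\pi_0(a_2)+\frac12\sum_{m=1}^J(y_m-y_{-m})\,\xi_mZ_m.$$
By \eqref{eq:y}, $\frac12(y_m-y_{-m})\xi_m=C_m+\frac14H(y_m^2-y_{-m}^2)$. We conclude with Lemma \ref{lem:WE} and Proposition \ref{prop:flat}.
\end{proof}

The next lemma contains all the estimates needed for the exceptional groups.

\begin{lem}\label{lem:Phi}
For every $J$ one has $\Phi_1>0$. If $J=2$, then $-\Phi_3\succ0$ and $156\,\Phi_1+49\,\Phi_3\succ0$.
\end{lem}

\begin{proof}
The first claim holds because $\Phi_1=2R_1+\sum_m\frac mJC_m$.

Let $J=2$. Then $P_3'(0)=-\frac32$ and $t_3(1)=-2$, so
$$\Phi_1=2R_1+\tfrac12C_1+C_2,\qquad\Phi_3=-3R_3-2C_1+C_2.$$
Realize $V_2$ as the fourth symmetric power of $\R^2$. Up to a phase, $x$ is the fourth power of one of the vectors $(1,\pm i)/\sqrt2$. Hence $|\langle x,x_m\rangle|^2=\frac1{16}\binom{4}{2+m}$, which gives $\xi_1^2\leq\beta$ and $\xi_2^2\leq\beta/4$.

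Squaring \eqref{eq:y} shows that $\xi_m^2\succeq m^2y_{\pm m}^2$, and so $\xi_m^2/m\succeq C_m$. With \eqref{eq:wolf} we obtain
$$8R_1\geq\beta\succeq C_1,\qquad\tfrac94R_3\geq\tfrac18\beta\succeq C_2.$$
Therefore $-\Phi_3\geq3R_3-C_2\succeq\frac34R_3$. Using $R_3\leq R_1$, we also get
$$156\,\Phi_1+49\,\Phi_3=312R_1-147R_3-20C_1+205C_2\succeq(312-147-160)R_1=5R_1.\qedhere$$
\end{proof}

\begin{thm}\label{thm:criterion}
Let $(\theta,\fs,V)$ be admissible. Suppose that $[\g_0,\g_0]$ is a non-zero direct sum of ideals, each of which can be identified with $\fsl(2,\R)$ so that:
\begin{itemize}
\item[(i)] the component of $x_0$ in this ideal is a multiple of $X$, and the component of each $Z^j$ is a multiple $\zeta_jY$ of $Y$;
\item[(ii)] the function $F=\sum_j\zeta_j\Phi_j$ satisfies $F\succ0$ or $-F\succ0$.
\end{itemize}
Then $(\rho_\varepsilon)_{0\leq\varepsilon\leq\varepsilon_0}$ is opening for $\varepsilon_0$ small enough.
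\end{thm}

\begin{proof}
We may assume that $h\in\fa$. The ideals correspond to pairwise orthogonal roots $\alpha_1,\dots,\alpha_s$. The roots vanishing on $h$ are the $\pm\alpha_i$, and the center of $\g_0$ is the common kernel of the $\alpha_i$ in $\fa$. Since $s\geq1$, the representation $\rho_0$ is not Borel Anosov.

Let $\gamma\neq1$ and $T=|\gamma|$. By Lemma \ref{lem:normal}, $\rho_\varepsilon(\gamma)$ is conjugate to $u_T$, where $u_t^{-1}\dot u_t=\ell_\varepsilon(p_t)$. This element is a product of commuting factors. One is the exponential of a central element $Th+O(\varepsilon T)$ of $\g_0$. The others are images of matrices $u^i_T\in\SL(2,\R)$, one for each ideal. All implicit constants are independent of $\gamma$.

Fix one ideal. Conjugating by $X$ if necessary, we may assume that $F\succ0$. The generator of $u^i_t$ is then
$$\varepsilon fX+\varepsilon^2(F_++H\chi)Y+O(\varepsilon^3),$$
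where $f$ and $F_+$ are continuous, $F_+\geq2c$, and $c>0$ is a constant. The gauge transformation $\exp(-\varepsilon^2\chi Y)$ turns it into $\varepsilon fX+\varepsilon^2F_+Y+O(\varepsilon^3)$. It does not change the conjugacy class of $u_T^i$, because the orbit is closed. For small $\varepsilon>0$, Proposition \ref{prop:cone} applies with the constant $c\varepsilon^2$. So $u^i_T$ has real eigenvalues, of moduli $e^{\pm\tau_i}$ with
$$\tau_i\geq c\varepsilon^2T,\qquad\tau_i=O(\varepsilon T).$$
We may take the same $c$ for all ideals.

Up to the Weyl group, $\lambda(\rho_\varepsilon(\gamma))$ is therefore the sum of the central element above and of $\sum_i\tau_i\alpha_i^\vee$. The root $\alpha_i$ takes the value $2\tau_i\geq2c\varepsilon^2T$ on this vector. Any root $\alpha$ other than the $\pm\alpha_i$ takes the value $T\alpha(h)+O(\varepsilon T)$, where $|\alpha(h)|\geq1$. For small $\varepsilon>0$, every root is thus at least $2c\varepsilon^2T$ in absolute value, and Theorem \ref{thm:KP} applies.
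\end{proof}

\section{The orthogonal groups.}\label{sec:orth}

\begin{prop}\label{prop:B}
For $n\geq4$, the algebra $\fso(n+1,n)$ has an admissible triple that satisfies the hypotheses of Theorem \ref{thm:criterion}, with $\fs$ principal in $\fso(n-1,n-2)\oplus\fso(2,1)$.
\end{prop}

\begin{proof}
Let $J=n-2\geq2$, and write $\R^{2n+1}=U\oplus W\oplus\R e$. Here $U=V_J$, the module $W$ is the adjoint representation of $\fsl(2,\R)$, and $e$ is invariant. Choose a scalar product for which this sum is orthogonal, $h$ and $h'$ are symmetric, and $k$ is skew-symmetric. Let $\vartheta$ be the involution equal to $(-1)^Jr$ on $U$, to $-r$ on $W$, and to $-1$ on $e$.

The form $q=\langle\cdot,\vartheta\cdot\rangle$ is $\fsl(2,\R)$-invariant. Its signatures on the three summands are $(J+1,J)$, $(2,1)$ and $(0,1)$, so $\g=\fso(q)$ is $\fso(n+1,n)$. Conjugation by $\vartheta$ is a Cartan involution $\theta$, equal to minus the transposition. The three summands are irreducible, pairwise non-isomorphic and of integer spin. So condition (ii) of Definition \ref{def:adm} holds.

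Identify $\g$ with $\Lambda^2\R^{2n+1}$ by $(u\wedge w)(y)=q(w,y)u-q(u,y)w$. Let $(s_i)$ be a basis of $\fsl(2,\R)=W$, and let $(s^i)$ be the dual basis for $q$. For $\delta\in\R$, let $V$ be the image of the equivariant map
$$U\to\g,\qquad u\mapsto u\wedge e+\delta\,\sigma(u),\qquad\text{where}\quad\sigma(u)=\sum_i(s_iu)\wedge s^i.$$
On $U\wedge e$ and on $U\wedge W$ one has $\theta=(-1)^{J+1}r$. So the triple is admissible for every $\delta$.

Let $u_m\in U$ and $w_m\in W$ be unit vectors of weight $m$. The algebra $[\g_0,\g_0]$ has two simple ideals. The first is $\fsl$ of the plane of weight $1$, which has basis $(u_1,w_1)$. The second is the algebra $\fso(2,1)$ of the space of weight $0$, which has basis $(u_0,w_0,e)$.

\medskip

We check condition (i). The vector $x_0$ is proportional to $u_0\wedge e+\delta\sigma(u_0)$, and $\sigma(u_0)$ is a combination of $u_1\wedge w_{-1}$ and $u_{-1}\wedge w_1$. So the first component of $x_0$ is off-diagonal. It is symmetric because $\theta x_0=-x_0$. The second component is a multiple of $u_0\wedge e$.

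The bracket of the images of $u,u'\in U$ is the sum of an element of $\fso(U)\oplus\fso(W)$ and of the cross term
\begin{equation}\label{eq:cross}
\delta\bigl([\sigma(u),u'\wedge e]-[\sigma(u'),u\wedge e]\bigr)=-2\delta\sum_iq(s_iu,u')\,s^i\wedge e.
\end{equation}
Elements of weight zero of $\fso(U)\oplus\fso(W)$ are diagonal in the basis $(u_1,w_1)$, and they kill $u_0$, $w_0$ and $e$. For $(u,u')=(u_J,u_{-J})$, the term \eqref{eq:cross} is $\delta$ times a non-zero multiple of $w_0\wedge e$, and it lies in a submodule of spin $1$.

Thus (i) holds in the first ideal. It holds in the second because $u_0\wedge e$ and $w_0\wedge e$ are orthogonal hyperbolic elements of $\fso(2,1)$.

\medskip

We now check condition (ii). In the second ideal, $\zeta_j=0$ for $j>1$, and $\zeta_1\neq0$ whenever $\delta\neq0$. So (ii) holds for $\delta\neq0$ by Lemma \ref{lem:Phi}.

For the first ideal, take $\delta=0$ first. Then $x_m$ is proportional to $u_m\wedge e$. By \eqref{eq:mean}, up to a positive factor independent of $m$, the element $Z_m\in\fso(U)$ acts by $\pm1$ on $u_{\pm m}$ and kills the other weight vectors. As in the proof of Lemma \ref{lem:WE}, $Z^j$ acts on $U$ as a positive multiple of $t_j(h)$. Hence $\zeta_j$ is a positive multiple of $t_j(1)$. Moreover $\sum_jt_j(m)\zeta_j$ is the $Y$-coordinate of $Z_m$, which is positive for $m=1$ and zero otherwise. Consequently, for some $c>0$,
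$$F=\sum_j2P_j'(0)\zeta_jR_j+c\,C_1.$$
This function is positive by Lemma \ref{lem:sign}. The numbers $\zeta_j$ depend continuously on $\delta$, and the functions $\Phi_j$ do not depend on $\delta$. So $F$ stays positive for small $\delta\neq0$.
\end{proof}

\section{The exceptional groups.}\label{sec:exc}

Let $\g$ be of type $G_2$, $F_4$, $E_7$ or $E_8$, and let $\theta$ be a Cartan involution equal to $-1$ on $\fa$. Let $\g=\g^+\oplus\g^-$ be the symmetric decomposition in which $\g^+\supset\fa$ is the subalgebra listed in Theorem \ref{thm:precise}. Both summands are $\theta$-stable. We identify $\fa$ with its dual using $\kappa$, which we write $(\cdot,\cdot)$ on $\fa$.

Let $h\in\fa$ be the half sum of the positive coroots of $\g^+$. Write $h=\sum c_\alpha\alpha^\vee$ over the simple roots of $\g^+$, and choose root vectors $e_\alpha$ with $[e_\alpha,-\theta e_\alpha]=\alpha^\vee$. Then $\sum\sqrt{c_\alpha}\,e_\alpha$ and its image by $\theta$ generate a principal subalgebra $\fs\subset\g^+$ on which $\theta=r$.

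The spins of $\g^+$ are its exponents. The $\g^+$-module $\g^-$ is respectively $V_{1/2}\otimes V_{3/2}$, the spin representation of $B_4$, the tensor product of $V_{1/2}$ with a half-spin representation of $D_6$, and a half-spin representation of $D_8$. Counting weights gives its spins.
$$
\begin{array}{c|c|l|l|c}
\g&\g^+&\text{spins of }\g^+&\text{spins of }\g^-&J\\\hline
G_2&A_1+A_1&1,1&1,2&1\\
F_4&B_4&1,3,5,7&2,5&2\\
E_7&A_1+D_6&1,1,3,5,5,7,9&2,3,4,5,7,8&2\\
E_8&D_8&1,3,5,7,7,9,11,13&2,4,5,7,8,9,11,14&2
\end{array}
$$
Let $V$ be the unique submodule of $\g^-$ whose spin is the number $J$ in the last column. Let $I$ be a set of representatives, up to sign, of the roots that vanish on $h$. The table shows that $I$ is not empty.

\begin{lem}\label{lem:pair}
After possibly replacing $\g$ by the isomorphic algebra $\g^+\oplus i\g^-$, the triple $(\theta,\fs,V)$ is admissible and satisfies condition (i) of Theorem \ref{thm:criterion}. The ideals are indexed by $\alpha\in I$, the elements $Z^j$ lie in $\fa$, and $\zeta_j$ is a positive multiple of $(\alpha,Z^j)$, with a factor independent of $j$.
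\end{lem}

\begin{proof}
The involution $\theta r$ commutes with $\fs$ and preserves $\g^-$, so it acts on $V$ by a sign. The real form $\g^+\oplus i\g^-$ contains $\fa$, so it is split. It has the Cartan involution $u+iv\mapsto\theta u-i\theta v$, for which the sign on $iV$ is the opposite one. Hence one of the two forms gives an admissible triple.

Since $h$ is regular in $\g^+$, we have $\g_0\cap\g^+=\fa$, and the roots in $I$ are weights of $\g^-$. The sum or the difference of two distinct roots in $I$ is never a root, since it would be a root of $\g^+$ vanishing on $h$. So $[\g_0,\g_0]$ is the direct sum of the copies of $\fsl(2,\R)$ attached to the roots $\alpha\in I$.

In each copy we take $Y=\alpha^\vee$ and $X=e_\alpha-\theta e_\alpha$, with $e_\alpha$ normalized as above. The vector $x_0$ lies in $\g^-$ and satisfies $\theta x_0=-x_0$, so its component is a multiple of $X$. Finally $Z^j\in\g_0\cap\g^+=\fa$, and its component is $\frac12\alpha(Z^j)Y$.
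\end{proof}

It remains to show that for each $\alpha\in I$ the function $F_\alpha=\sum_j(\alpha,Z^j)\Phi_j$ satisfies $F_\alpha\succ0$ or $-F_\alpha\succ0$. By \eqref{eq:mean}, $Z_J$ is the \emph{mean weight} of $x_J$. This is the average of the $\fa$-weights of $\g^-$, weighted by the squared norms of the components of $x_J$.

\begin{prop}\label{prop:exc}
In each of the four cases the hypotheses of Theorem \ref{thm:criterion} hold.
\end{prop}

\begin{proof}
\emph{Type $G_2$.} Write the weights as pairs $(m_1,m_2)$ of weights for the long and the short factor. The squared norm is proportional to $3m_1^2+m_2^2$, and $I$ consists of $\alpha=(\frac12,-\frac12)$. The unit highest vector of $V_1\subset V_{1/2}\otimes V_{3/2}$ has squared coordinates $\frac34$ on the weight $(-\frac12,\frac32)$ and $\frac14$ on the weight $(\frac12,\frac12)$. So $Z^1=Z_1=(-\frac14,\frac54)$, and $(\alpha,Z^1)$ is proportional to $-\frac38-\frac58\neq0$. Thus $F_\alpha$ is a non-zero multiple of $\Phi_1$, and Lemma \ref{lem:Phi} applies.

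\medskip

\emph{Types $F_4$ and $E_8$.} The spins $1$ and $3$ each occur once in $\g^+$. So $Z^1$ is a multiple of $h$, and $F_\alpha=(\alpha,Z^3)\Phi_3$. By Lemma \ref{lem:Phi} it suffices to prove that $(\alpha,Z^3)\neq0$.

Suppose that $Z^3=0$. By Lemma \ref{lem:WE} we would have $[V,V]\subset\fs$, so $\fs\oplus V$ would be a subalgebra. It is $\theta$-stable, hence reductive. It has dimension $8$ and no center, so its complexification is $\fsl(3,\C)$, in which $\fs$ is principal.

The largest weight $p$ of $h$ on $\g$ is $7$ for $F_4$ and $14$ for $E_8$, and it has multiplicity one. Since $\g$ is self-dual, the irreducible $\fsl(3,\C)$-module that contains this weight is self-dual. Its highest weight is therefore $(p/2,p/2)$, and its dimension is $(p/2+1)^3$. This is impossible, because $7$ is odd and $8^3>248$. So $Z^3\neq0$.

In the standard coordinates, $h=(4,3,2,1)$ for $F_4$ and $h=(7,6,\dots,1,0)$ for $E_8$. Put $l=4$ and $l=7$ respectively. The vector $Z^3$ is a non-zero multiple of $p_l(h)$, computed coordinatewise. A root $\alpha\in I$ has coordinates $\pm\frac12$, with signs such that $\sum_{m=1}^l\pm m=0$. So $(\alpha,Z^3)$ is a non-zero multiple of $\sum_{m=1}^l\pm m^3$, with the same signs.

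For $F_4$ this sum is $\pm(64-27-8+1)\neq0$. For $E_8$, the indices that carry the same sign as $7$ form one of the sets
$$\{7,6,1\},\quad\{7,5,2\},\quad\{7,4,3\},\quad\{7,4,2,1\}.$$
Their sums of cubes are $560$, $476$, $434$ and $416$. None of these equals $\frac12\sum_{m=1}^7m^3=392$.

\medskip

\emph{Type $E_7$.} Normalize the roots to have squared norm $2$. Let $\pm\eta$ be the weights of the factor $V_{1/2}$, so that $(\eta,\eta)=\frac12$. In the Cartan subalgebra of $D_6$, the components of spins $1$ and $3$ are spanned by
$$d=(5,4,3,2,1,0)\quad\text{and}\quad v=\tfrac16p_5(d)=(30,-6,-22,-23,-14,0).$$
One has $(d,d)=55$ and $(v,v)=2145$. The half-spin representation is $V_{15/2}\oplus V_{9/2}\oplus V_{5/2}$, and $V\subset V_{1/2}\otimes V_{5/2}$.

The orthogonal compression of $v$ to each summand $V_l$ has spin $3$ and weight $0$. So it equals $c_lp_l(h)$ for some number $c_l$. We find these numbers from the traces of $v$ on the weight spaces.

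A half-spin weight is determined by the subset of $\{1,\dots,5\}$ that indexes its negative coordinates. For the eigenvalues $\frac{15}2$, $\frac92$ and $\frac52$ of $d$, these subsets are respectively $\emptyset$; then $\{3\},\{2,1\}$; then $\{5\},\{4,1\},\{3,2\}$. The corresponding traces of $v$ are $-\frac{35}2$, $24$ and $-\frac{35}2$. Therefore
$$\tfrac{1365}2c_{15/2}=-\tfrac{35}2,\qquad-\tfrac{801}2c_{15/2}+126\,c_{9/2}=24,$$
$$-\tfrac{795}2c_{15/2}-105\,c_{9/2}+15\,c_{5/2}=-\tfrac{35}2.$$
This gives $c_{15/2}=-\frac1{39}$, $c_{9/2}=\frac{17}{156}$ and $c_{5/2}=-\frac{13}{12}$.

The vector $x_2\in V_{1/2}\otimes V_{5/2}$ has squared coordinates $\frac56$ on the weight $(-\frac12,\frac52)$ and $\frac16$ on the weight $(\frac12,\frac32)$. So the component of $Z_2$ along $\eta$ is $-\frac23\eta$. Since $p_{5/2}(\frac52)=15$ and $p_{5/2}(\frac32)=-21$, we also have
$$(d,Z_2)=\tfrac56\cdot\tfrac52+\tfrac16\cdot\tfrac32=\tfrac73,\qquad(v,Z_2)=-\tfrac{13}{12}\bigl(\tfrac56\cdot15-\tfrac16\cdot21\bigr)=-\tfrac{39}4.$$
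Hence
$$Z^1=-\tfrac23\eta+\tfrac7{165}d,\qquad Z^3=-\tfrac1{220}v.$$

We may take for $I$ the roots $\alpha=\eta+\nu$, where $\nu$ is a half-spin weight with $(\nu,d)=-\frac12$. The positive coordinates of $\nu$ among $\{1,\dots,5\}$ are indexed by $\{5,2\}$, $\{4,3\}$ or $\{4,2,1\}$. Accordingly $2(\nu,v)$ equals $49$, $-21$ or $-51$. In all three cases $(\alpha,Z^1)=-\frac13-\frac7{330}=-\frac{156}{440}$. So $-440F_\alpha$ is one of
$$156\,\Phi_1+49\,\Phi_3,\qquad156\,\Phi_1-21\,\Phi_3,\qquad156\,\Phi_1-51\,\Phi_3.$$
Each of these functions is $\succ0$ by Lemma \ref{lem:Phi}.
\end{proof}

\section{Borel Anosov representations that are not Hitchin.}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Propositions \ref{prop:B} and \ref{prop:exc} provide, in each case, an admissible triple that satisfies the hypotheses of Theorem \ref{thm:criterion} and whose subalgebra $\fs$ is principal in the stated subalgebra. The hyperbolic structure on $S$ was arbitrary. Theorem \ref{thm:criterion} gives the required opening path.
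\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:precise} gives an opening path in types $B_n$ for $n\geq4$, $G_2$, $F_4$, $E_7$ and $E_8$. By Lemma \ref{lem:fold}, we obtain one in type $B_3$ from $G_2$, in type $D_n$ from $B_{n-1}$ for every $n\geq4$, and in type $E_6$ from $F_4$. On each of these paths, $\rho_\varepsilon$ is Borel Anosov for $\varepsilon>0$. By the same lemma it is not Hitchin.
\end{proof}

\begin{thebibliography}{Wolp87}

\bibitem[Bar10]{Bar} T. Barbot, \emph{Three-dimensional Anosov flag manifolds}, Geom. Topol. 14 (2010), 153--191.

\bibitem[BDL26]{BDL} S. Bronstein, C. Davalo and Q. Li, \emph{Anosov representations from cyclic Higgs bundles}, arXiv:2611.14302.

\bibitem[Can]{Can} R. Canary, \emph{Anosov representations: informal lecture notes}.

\bibitem[CT20]{CT} R. Canary and K. Tsouvalas, \emph{Topological restrictions on Anosov representations}, J. Topol. 13 (2020), 1497--1520.

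\bibitem[CM93]{CM} D. Collingwood and W. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[Dav22]{Dav} C. Davalo, \emph{Maximal and Borel Anosov representations into $\Sp(4,\R)$}, arXiv:2201.05584.

\bibitem[FG06]{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006), 1--211.

\bibitem[GW12]{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

\bibitem[Hit92]{Hit} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992), 449--473.

\bibitem[KP22]{KP} F. Kassel and R. Potrie, \emph{Eigenvalue gaps for hyperbolic groups and semigroups}, J. Mod. Dyn. 18 (2022), 161--208.

\bibitem[Lab06]{Lab} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006), 51--114.

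\bibitem[LW18]{LW} F. Labourie and R. Wentworth, \emph{Variations along the Fuchsian locus}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 487--547.

\bibitem[Lew80]{Lew} J. Lewowicz, \emph{Lyapunov functions and topological stability}, J. Differential Equations 38 (1980), 192--209.

\bibitem[Woj85]{Woj} M. Wojtkowski, \emph{Invariant families of cones and Lyapunov exponents}, Ergodic Theory Dynam. Systems 5 (1985), 145--161.

\bibitem[Wolf12]{Wolf} M. Wolf, \emph{The Weil--Petersson Hessian of length on Teichm\"uller space}, J. Differential Geom. 91 (2012), 129--169.

\bibitem[Wolp87]{Wolp} S. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. 25 (1987), 275--296.

\bibitem[YZ26]{YZ} Z. Yao and J. Zhang, \emph{Non-Hitchin Borel Anosov representations from surface groups to $\SL_{3k}\R$}, arXiv:2609.12809.

\end{thebibliography}

\end{document}
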